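\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\def\bfA{{\bf A}}
\def\bfF{{\bf F}}
\def\bfG{{\bf G}}
\def\bfP{{\bf P}}
\def\bfZ{{\bf Z}}
\def\calA{{\mathcal A}}
\def\calL{{\mathcal L}}
\def\calN{{\mathcal N}}
\def\calO{{\mathcal O}}
\def\calP{{\mathcal P}}
\def\calQ{{\mathcal Q}}
\def\gtp{{\mathfrak p}}
\def\Spec{{\rm Spec}}
\def\Frac{{\rm Frac}}
\def\Gal{{\rm Gal}}
\def\an{{\rm an}}
\def\veps{\varepsilon}
\def\lan{\langle}
\def\ran{\rangle}
\def\ol{\overline}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}

\begin{document}
\title{Abhyankar's problem for punctured tubular neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the complement of a normal crossings divisor in a formal polydisc of characteristic $p$. We determine the Galois groups of its \'etale covers that are wild along at most one branch. We remove the restriction on the branches for every group whose quasi-$p$ part is not a product of two smaller normal subgroups. The main tool is a necessary and sufficient condition for solving an embedding problem by an \'etale cover of the affine line over an arbitrary large field.
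\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. This paper asks which finite groups are Galois groups of \'etale covers of a punctured tubular neighborhood of a divisor. Ben-Bassat and Temkin \cite{BT} used such neighborhoods to glue coherent sheaves, and one of their motives was the patching by which Harbater constructs covers with a prescribed group. Locally, the ring of functions on the neighborhood is $R[1/f]$ with $R$ an $f$-adically complete ring. The basic example is
$$X_{n,t}=\Spec\big(k[[x_1,\dots,x_n]][1/x_1\cdots x_t]\big),\qquad n\ge 2,\quad 1\le t\le n.$$

Let $p(G)$ be the subgroup of a finite group $G$ generated by its $p$-subgroups. Abhyankar \cite{Ab1} conjectured that $G$ is a Galois group over $X_{n,t}$ if and only if $G/p(G)$ is abelian with at most $t$ generators. This is true for $t=1$ by Harbater and Stevenson \cite{HS}. For $t\ge2$ it was disproved by Harbater and van der Put \cite{HP}, who found that an abelian subgroup with at most $t$ generators must surject onto $G/p(G)$. We show that their condition is still insufficient, and we replace it with the following one.
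\begin{itemize}
\item[$(\ast_t)$] There are a $p$-subgroup $Q$ and an abelian subgroup $A$ of order prime to $p$ with at most $t$ generators, such that $A$ normalizes $Q$ and $G=\lan Q^G\ran A$.
\end{itemize}
Our main result, Theorem \ref{mainth}, says that $(\ast_t)$ holds if and only if $G$ is the group of a cover of $X_{n,t}$ that is tame along $x_2,\dots,x_t$. If $p(G)$ is not a product of two smaller normal subgroups of $G$, for example if it is quasisimple, then $(\ast_t)$ characterizes the Galois groups of \emph{all} covers of $X_{n,t}$. For the remaining groups, when several branches are wild, we obtain a necessary condition and a sufficient one, but not a criterion.

\subsection{The role of $Q$}
A curve in characteristic $p$ absorbs any quasi-$p$ group at one point at infinity. In higher dimensions the wild inertia along a branch is normalized by the tame monodromy of all the other branches, and this can force it to vanish. The same phenomenon occurs on the affine line over a non-closed field $F$, where $\Gal_F$ normalizes the wild inertia at infinity. We prove that over a large field this is the only obstruction (Theorem \ref{largeth}). We then apply this to $F=\Frac(R)$ and substitute for the coordinate a function with a pole along the divisor.

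\subsection{Overview of the paper}
In \S\ref{constrsec} we glue torsors on the analytic line and solve the problem over large fields. This uses a key lemma about the line over $k$, stated as Lemma \ref{keylem} and proved in \S\ref{keysec}. In \S\ref{tubsec} we pass to punctured tubular neighborhoods and prove the main result. Examples and the remaining questions are in \S\ref{examsec}.

\subsection{Related problems}
Raynaud \cite{Ra} and Harbater \cite{Ha} determined the Galois groups over affine curves over $k$, and Pop \cite{P1} solved the corresponding embedding problems. Our patching in \S\ref{patchsec} is an equivariant form of Raynaud's, including his Runge approximation for $p$-groups. Over a large field, Pop \cite{P2} solved all split embedding problems by covers of the line with unrestricted branch locus. The issue here is to keep the cover \'etale over $\bfA^1$.

The key lemma is the wild part of Abhyankar's inertia conjecture \cite{Ab2}; see the survey \cite{HOPS}. It is classical for Sylow subgroups, and other cases were treated in \cite{BP,DK}. Sylow subgroups do not suffice for our purposes (Example \ref{mainexam}), and we know of no published proof in general, so we give one. It uses Raynaud's theorem, a zipper lemma of Guralnick and Tracey \cite{GT}, and, for odd $p$ only, the classification of finite simple groups.

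\subsection{Applications}
Theorem \ref{largeth} describes the finite quotients of $\pi_1(\bfA^1_F)$ for $F=\bfF_q((s))$, for iterated Laurent series fields, and for pseudo-algebraically closed fields. The construction in Theorem \ref{tubth} applies to every affine piece of a punctured tubular neighborhood of a divisor in a smooth variety of dimension at least two.

\subsection{Conventions}
All fields have characteristic $p$, and all torsors are \'etale. The \emph{monodromy group} of a torsor under a finite group is the stabilizer of a connected component. The \emph{geometric} monodromy group is the one obtained over an algebraically closed ground field. We write $\lan Q^H\ran$ for the group generated by the $H$-conjugates of $Q$.

A field $F$ is \emph{large} if every $F$-scheme of finite type with an $F((\veps))$-point has an $F$-point \cite{P2}. The fraction field of a domain which is complete along a non-zero ideal is large \cite{P3}. Analytic spaces are those of Berkovich \cite{Be}.

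\section{Some constructions of torsors}\label{constrsec}

\subsection{Torsors on the analytic line}
Torsors glue along admissible coverings, since coherent algebras do. We will also use the following standard facts.

\begin{lem}\label{stdlem}
Let $K$ be a complete non-trivially valued field.

(i) A torsor on $\bfA^{1,\an}_K$ or $\bfG_{m,K}^\an$ is algebraic if near each puncture it extends to a finite branched cover of a disc.

(ii) Let $\calA$ be a $K$-affinoid algebra. On a small enough domain $|v|\le\delta$, a torsor over $\calA\{v\}$ is isomorphic to the pullback of its restriction to $v=0$.

(iii) The geometric monodromy group of an algebraic torsor on $\bfA^1_K$ is attained on every sufficiently large closed disc.
\end{lem}
\begin{proof}
Part (i) is GAGA on $\bfP^1$. For (ii), the finite \'etale scheme of isomorphisms has a section along $v=0$, which extends by Newton's method. For (iii), the number of geometric components over a growing disc is non-increasing. Its limit is the number of components of the analytification, which is the number of algebraic components.
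\end{proof}

\begin{lem}\label{rungelem}
Let $\calQ$ be a finite \'etale group scheme of $p$-power order over a field $K$. The map $H^1(A,\calQ)\to H^1(B,\calQ)$ is surjective in the following cases.

(i) $K$ is complete, $B$ is $K$-affinoid, and $A\to B$ is a map of $K$-algebras with dense image.

(ii) $\calQ$ is constant, $A=K[w]$ and $B=K((1/w))$.
\end{lem}
\begin{proof}
Let $Z$ be the $p$-torsion of the center of $\calQ$. Then $Z$ is the kernel of $\varphi-1$ on a vector group $V$ with a $p$-linear endomorphism $\varphi$. Hence $H^1(A,Z)=V(A)/(\varphi-1)V(A)$ and $H^2(A,Z)=0$, and similarly for $B$. A small element $v\in V(B)$ equals $(1-\varphi)\sum_{i\ge0}\varphi^i(v)$. So $H^1(A,Z)\to H^1(B,Z)$ is onto in both cases.

Given a $\calQ$-torsor over $B$, its quotient by $Z$ comes from $A$ by induction. The latter torsor lifts to a $\calQ$-torsor over $A$ because $H^2(A,Z)=0$. Over $B$ this lift differs from the given torsor by a class in $H^1(B,Z)$, and that class also comes from $A$.
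\end{proof}

\subsection{Patching}\label{patchsec}

\begin{defin}
Let $Q$ be a $p$-subgroup of a finite group $G$. A subgroup $H\subseteq G$ is \emph{$Q$-admissible} if, over some algebraically closed field $K$, there is a connected $H$-torsor $S$ on $\bfA^1_K$ whose restriction to $K((1/w))$ is induced from an $(H\cap Q)$-torsor. Here $w$ is the coordinate.
\end{defin}

The reduction at infinity is a section of $S/(H\cap Q)$, so it is defined over a punctured \'etale neighborhood of $\infty$. By spreading out and specializing, we may therefore assume that $S$ and the reduction are defined over a finite field, with $S$ geometrically connected. The group $Q$ itself is $Q$-admissible, since the maximal pro-$p$ quotient of $\pi_1(\bfA^1_k)$ is free of infinite rank.

\begin{prop}\label{patchprop}
Let $F$ be an infinite field and $K=F((\veps))$. Let $\calQ\subseteq\calP$ be finite \'etale group schemes over $F$ whose groups of geometric points are $Q\subseteq P$, with $Q$ a $p$-group. Let $H_1,\dots,H_m\subseteq P$ be $Q$-admissible. Then there is a $\calP$-torsor on $\bfA^1_K$, trivial at $0$, with a geometric monodromy group that is $Q$-admissible and contains $Q,H_1,\dots,H_m$.
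\end{prop}
\begin{proof}
Set $H_0=Q$ and $Q_j=H_j\cap Q$. Choose a finite Galois extension $F'/F$ which splits $\calP$, and over which there are geometrically connected $H_j$-torsors $S_j$ on the $w$-line that reduce to $Q_j$ at infinity. By Lemma \ref{rungelem}(ii), there are $Q_j$-torsors $\tau_j$ on $\bfA^1_{F'}$ with
\begin{equation}\label{germeq}
S_j\simeq\tau_j\times^{Q_j}H_j\quad\text{over }F'((1/w)).
\end{equation}
We take $\tau_0=S_0$.

Choose non-zero, pairwise non-conjugate primitive elements $a_0,\dots,a_m$ of $F'/F$, with minimal polynomials $f_j$. The Weierstrass domain $|zf_0\cdots f_m|\le|\veps|$ in $\bfA^{1,\an}_K$ is the disjoint union of a disc around $0$ and of the $F'((\veps))$-discs $D_j=\{|z-a_j|\le|\veps|\}$. Thus $K[z]$ is dense in $K\times\prod\calO(D_j)$, where the first factor is evaluation at $0$.

Pull $S_j$ and $\tau_j$ back to $D_j$ by $w=(z-a_j)/\veps^2$. On the circle $C_j=\{|z-a_j|=|\veps|\}$ we have $|w|>1$, and $F'$ is trivially valued. So all series in $F'((1/w))$ converge there, and (\ref{germeq}) holds on $C_j$. By Lemma \ref{rungelem}(i), there is a $\calQ$-torsor $\tau$ on $\bfA^1_K$ which is trivial at $0$ and restricts to $\tau_j\times^{Q_j}Q$ on each $D_j$.

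Let $O$ be the complement of the open discs $D_j-C_j$ for $j\ge1$. Glue $\tau\times^\calQ\calP$ on $O$ to $S_j\times^{H_j}P$ on $D_j$ along the circles $C_j$. The result is algebraic by Lemma \ref{stdlem}(i).

Now pass to a completed algebraic closure of $F'((\veps))$. Each $S_j$ is connected over $D_j$, since over the subdisc $|w|\le1$ it has a smooth model with connected reduction. In particular $\tau|_O$ is connected, because $O$ contains $D_0$. The component of the glued torsor that contains $\tau|_O$ meets every $S_j|_{D_j}$, and hence contains it. Its stabilizer contains $Q$ and all $H_j$, and at infinity it reduces to $\tau$.
\end{proof}

Taking $F=k$, we see that $G$ has a largest $Q$-admissible subgroup, and that this subgroup contains $Q$.

\subsection{The affine line over a large field}

\subsubsection{The key lemma}
The proof of the next statement is given in \S\ref{keysec}. It uses nothing from this paper beyond the results above.

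\begin{lem}\label{keylem}
If $Q$ is a $p$-subgroup of a finite group $G$ and $\lan Q^G\ran=G$, then $G$ is $Q$-admissible.
\end{lem}

\subsubsection{Embedding problems}

\begin{theor}\label{largeth}
Let $F$ be a large field, let $P$ be a normal subgroup of a finite group $G$, and let $\beta\colon\Gal_F\to G/P$ be a homomorphism. The following conditions are equivalent.

(a) There is a homomorphism $\rho\colon\pi_1(\bfA^1_F)\to G$ which lifts $\beta$ and maps $\pi_1(\bfA^1_{\ol F})$ onto $P$.

(b) There is a lift $\alpha\colon\Gal_F\to G$ of $\beta$ whose image normalizes a $p$-subgroup $Q\subseteq P$ with $\lan Q^P\ran=P$.

Given $\alpha$ as in (b), one can choose $\rho$ with fiber $\alpha$ at $0$. Consequently, $G$ is a quotient of $\pi_1(\bfA^1_F)$ if and only if $G=\lan Q^G\ran\Gamma$, where $Q$ is a $p$-subgroup normalized by a subgroup $\Gamma$ that is a quotient of $\Gal_F$.
\end{theor}
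\begin{proof}
Assume (b), and let $E$ be the $G$-torsor over $F$ defined by $\alpha$. Twisting by $E$ gives group schemes $\calQ\subseteq\calP\subseteq{\rm Aut}_G(E)$. By Lemma \ref{keylem} and Proposition \ref{patchprop}, there is a geometrically connected $\calP$-torsor on $\bfA^1_{F((\veps))}$ which is trivial at $0$. It descends, together with the trivialization, to a finitely generated $F$-subalgebra of $F((\veps))$. After a localization all fibers are geometrically connected. Since $F$ is large, we can specialize to such a torsor $T$ on $\bfA^1_F$. Then $T\times^\calP E$ defines $\rho$.

Assume (a). Let $W$ be the wild inertia subgroup of $\Gal_{F((1/z))}$ and set $Q=\rho(W)$. Since $\beta$ is unramified at infinity, $Q\subseteq P$. The geometric $P/\lan Q^P\ran$-torsor is tame at infinity, hence trivial, so $\lan Q^P\ran=P$. A compatible system of roots of $z$ of order prime to $p$ splits the map $\Gal_{F((1/z))}/W\to\Gal_F$. This splitting lifts to $\Gal_{F((1/z))}$, because $W$ is a pro-$p$ group and ${\rm cd}_p(\Gal_F)\le1$. Composing the lift with $\rho$ gives $\alpha$.

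In the last assertion, necessity follows by taking for $P$ the geometric monodromy group. For sufficiency take $P=\lan Q^G\ran$, and note that $G=\Gamma P$ implies $\lan Q^P\ran=P$.
\end{proof}

\section{Punctured tubular neighborhoods}\label{tubsec}

\subsection{Construction of covers}
Let $R$ be a regular $k$-algebra which is a domain and is $f$-adically complete for some $f\ne0$. Assume that $R$ has a maximal ideal of height $n\ge2$ with residue field $k$. Besides $k[[x_1,\dots,x_n]]$, this includes the completion of a smooth affine variety of dimension $n$ along a connected principal divisor.

Set $F=\Frac(R)$, and let $F_\gtp$ be its completion at a prime $\gtp$ of height one. Fix $0\ne g\in R$ and set $X=\Spec(R[1/fg])$.

\begin{theor}\label{tubth}
Let $P$ be a normal subgroup of a finite group $G$. Let $E$ be a $G$-torsor on $X$ whose monodromy group normalizes a $p$-subgroup $Q\subseteq P$ with $\lan Q^P\ran=P$. Then there is a $G$-torsor $E'$ on $X$ such that $E'/P\simeq E/P$ and the monodromy group of $E'$ contains $P$. Moreover, $E'\simeq E$ over $F_\gtp$ for each prime $\gtp$ of height one that contains $g$ but not $f$.
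\end{theor}
\begin{proof}
Step 1. \emph{A torsor on $\bfA^1\times X$.} The field $F$ is large. So Theorem \ref{largeth} gives a $G$-torsor $T$ on $\bfA^1_F$ with fiber $E$ at $0$, with geometric monodromy group $P$, and with $T/P$ pulled back from $E/P$. Choose a non-zero multiple $h$ of $fg$ such that $T$ extends over $R[1/h]$ and all its geometric fibers there have monodromy group $P$.

For each of the finitely many primes $\gtp\ni h$ of height one, Lemma \ref{stdlem}(ii) shows that $T$ is pulled back from $E$ on a small $F_\gtp$-disc around $0$. After the substitution $z\mapsto h^Nz$ with $N$ large, this holds on the closed unit disc for all these $\gtp$. If $\gtp\in X$, it follows that $T$ is unramified at the generic point of $\bfA^1\times V(\gtp)$. By purity of the branch locus, $T$ extends to $\bfA^1\times X$.

For $\phi\in R[1/f]$, let $E_\phi$ be the restriction of $T$ to the section $z=\phi$. Then $E_\phi/P\simeq E/P$. If $\gtp$ contains $g$ but not $f$, then $\phi$ lies in the unit $F_\gtp$-disc, so $E_\phi\simeq E$ over $F_\gtp$. It remains to find $\phi$ such that the monodromy group of $E_\phi$ contains $P$.

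Step 2. \emph{The choice of $\phi$.} Choose regular parameters $y_1,\dots,y_n$ at the given maximal ideal, so that $R\subseteq k[[y_1,\dots,y_n]]$. Subtracting suitable powers of $y_1$ from the other parameters, we can assume that $h(y_1,0,\dots,0)\ne0$. Set $K=k((s))$ and define
$$\psi_N\colon R\to K\{u\},\qquad y_1\mapsto s,\quad y_2\mapsto s^Nu,\quad y_i\mapsto0\ \ (i>2).$$
Let $\gamma\colon R\to K$ be the value of $\psi_N$ at $u=0$. For large $N$, the elements $\psi_N(h)/\gamma(h)$ and $\psi_N(f)/\gamma(f)$ are at distance less than $1$ from $1$. In particular, $\psi_N$ maps the unit disc to $\Spec(R[1/h])$.

By Lemma \ref{stdlem}(iii), the fiber $T_\gamma$ has geometric monodromy group $P$ on some disc $\Delta=\{|z|\le|s|^{-M}\}$. By Lemma \ref{stdlem}(ii), for large $N$ the pullback of $T$ by $\psi_N$ to $\{|u|\le1\}\times\Delta$ comes from $T_\gamma|_\Delta$. Fix such an $N$.

Since $R$ is $f$-adically complete, $f$ lies in the maximal ideal, so $\gamma(f)$ has order $e>0$. Choose $b$ with $a=be-M-N\ge0$, and set $\phi=y_1^ay_2/f^b$. Then $\psi_N(\phi)=cs^{-M}u(1+\delta)$ with $c\in k^\times$ and $|\delta|<1$. So $\psi_N(\phi)$ is an isomorphism of the unit disc onto $\Delta$, and it identifies the pullback of $E_\phi$ with $T_\gamma|_\Delta$. Hence the monodromy group of $E_\phi$ contains $P$.
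\end{proof}

\subsection{The main result}

\begin{theor}\label{mainth}
Let $n\ge2$ and $1\le t\le n$, and let $G$ be a finite group.

(i) There is a connected $G$-torsor on $X_{n,t}$ that is tamely ramified along $x_2,\dots,x_t$ if and only if $G$ satisfies $(\ast_t)$.

(ii) Assume that $G$ is a quotient of $\pi_1(X_{n,t})$. Then there are $p$-subgroups $Q_1,\dots,Q_t$ whose conjugates together generate $p(G)$, such that each $Q_i$ is normalized by an abelian subgroup $A_i$ of order prime to $p$, with at most $t$ generators and with $G=p(G)A_i$.

(iii) Assume that $p(G)$ is not a product of two smaller normal subgroups of $G$. Then $G$ is a quotient of $\pi_1(X_{n,t})$ if and only if it satisfies $(\ast_t)$.
\end{theor}
\begin{proof}
By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the covers of $X_{n,t}$ that are tame along all branches are dominated by the Kummer covers $x_i^{1/m}$. So the tame fundamental group is $C^t$, where $C=\prod_{\ell\ne p}\bfZ_\ell(1)$.

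Assume $(\ast_t)$ and set $P=\lan Q^G\ran$. Since $G=AP$, we have $P=\lan Q^P\ran$. Let $E$ be induced from a connected tame $A$-torsor, and apply Theorem \ref{tubth} with $f=x_1$ and $g=x_2\cdots x_t$. The monodromy group of $E'$ contains $P$ and surjects onto $G/P$, so $E'$ is connected. It is tame along $x_2,\dots,x_t$ because $E$ is.

Conversely, let $\rho\colon\pi_1(X_{n,t})\to G$ be surjective, and let $Q_i$ be the image of a wild inertia group along $x_i=0$. Modulo the normal closure of all the $Q_i$ the cover is tame, so this normal closure is $p(G)$.

Embed the completion of the function field along $x_i=0$ into a field $L_i$ of iterated Laurent series in $x_1,\dots,x_n$, with $x_i$ as the last variable. The image of $\Gal_{L_i}$ lies in the decomposition group along $x_i=0$, so it normalizes $Q_i$. The Kummer characters of $x_1,\dots,x_n$ present $\Gal_{L_i}$ as an extension of $C^n$ by a pro-$p$ group, and this extension splits by the Schur--Zassenhaus theorem. Let $A_i$ be the image in $G$ of the first $t$ factors of $C^n$. These factors map onto the tame fundamental group of $X_{n,t}$, so $A_i$ surjects onto $G/p(G)$. This proves (ii).

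If the cover is tame along $x_2,\dots,x_t$, then $Q_i=1$ for $i>1$, and $(Q_1,A_1)$ satisfies $(\ast_t)$. Under the hypothesis of (iii), one of the normal subgroups $\lan Q_i^G\ran$ equals $p(G)$, and $(Q_i,A_i)$ satisfies $(\ast_t)$.
\end{proof}

\section{Proof of the key lemma}\label{keysec}

Suppose that Lemma \ref{keylem} fails. Choose a counterexample $(G,Q)$ with $|G|$ minimal, and then with $|Q|$ minimal. Let $M\ne G$ be the largest $Q$-admissible subgroup.

\subsection{Reduction to almost simple groups}

\begin{lem}\label{redlem}
The group $Q=\lan g\ran$ has order $p$ and lies in a unique maximal subgroup $L$ of $G$. Moreover, $M\subseteq L$, and $G=T\lan g\ran$ is almost simple with socle $T$.
\end{lem}
\begin{proof}
Step 1. \emph{The subgroup $L$.} Guralnick and Tracey \cite{GT}, extending results of Wielandt and Flavell, proved the following. If $Q$ is a proper subgroup of a finite group $G$ and $\lan Q^G\ran=G$, then either $G$ is generated by the proper subgroups $H\supseteq Q$ with $\lan Q^H\ran=H$, or $Q$ lies in a unique maximal subgroup. By minimality, all such $H$ lie in $M$. So $Q$ lies in a unique maximal subgroup $L$. Every proper subgroup containing $Q$ lies in $L$, and in particular $M$ does.

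Step 2. \emph{$L$ contains no non-trivial normal subgroup of $G$.} Let $N\subseteq L$ be a minimal normal subgroup of $G$. Choose a Sylow $p$-subgroup $N_p$ of $N$ normalized by $Q$. By the Frattini argument, $G=N\cdot N_G(N_p)$. So $N_G(N_p)$ contains $Q$ and does not lie in $L$, which means that $N_p$ is normal in $G$. Thus $N$ is either an elementary abelian $p$-group or a group of order prime to $p$.

Let $\pi=\pi_1(\bfA^1_k)$. By minimality, there is a surjection $\ol\rho\colon\pi\to G/N$ which maps an inertia group $I$ at infinity into $QN/N$. Since $\pi$ is projective \cite{Se}, $\ol\rho$ lifts to $\rho\colon\pi\to G$. We claim that one can arrange $\rho(I)\subseteq Q$ while keeping $\rho(\pi)N=G$. Then $\rho(\pi)\subseteq M\subseteq L$, which is absurd because $N\subseteq L$.

If $|N|$ is prime to $p$, pull back by $z\mapsto z^{|N|}$. This preserves the monodromy group and makes $\rho(I)$ a $p$-subgroup of $QN$, which we conjugate into $Q$.

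If $N$ is a $p$-group, then $\ol\rho|_I$ lifts to a map $I\to Q$, because the maximal pro-$p$ quotient of $I$ is free. This lift differs from $\rho|_I$ by a cocycle with values in $N$. The cokernel of $H^1(\pi,N)\to H^1(I,N)$ embeds in $H^2_c(\bfA^1_k,N)$, which vanishes because a proper curve over $k$ has $p$-cohomological dimension at most $1$. So the cocycle extends to $\pi$, and we twist $\rho$ by the extension.

Step 3. \emph{The socle.} Let $N$ be a minimal normal subgroup. By Step 2, $NQ$ does not lie in $L$, so $G=NQ$. The group $G$ is not a $p$-group, since $\lan Q^G\ran=G\ne Q$. Also, $Q$ is not a Sylow subgroup. Otherwise Raynaud's theorem \cite{Ra} would give a connected $G$-torsor on $\bfA^1_k$, and a Kummer pullback would show that $G$ is $Q$-admissible. Hence $N$ is a product of non-abelian simple groups, which $Q$ permutes transitively. It is the only minimal normal subgroup, because $G/N$ is a $p$-group.

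Let $g\in Q$ have order $p$, and let $H$ be the smallest subnormal subgroup of $G$ containing $g$. Then $H=\lan g^H\ran$, and $H$ contains a minimal subnormal subgroup of $G$, that is, a simple factor of $N$. If $Q\ne\lan g\ran$, then $H$ is $\lan g\ran$-admissible by minimality. So $M$ contains $H$ and $Q$, and hence $N$, contrary to Step 2. Thus $Q=\lan g\ran$.

Finally, suppose that $N$ has $p$ factors. For each cyclic subgroup $B$ of the first factor, $\lan B,g\ran$ is solvable and so lies in $L$. These subgroups generate $G$, a contradiction. So $N$ is simple.
\end{proof}

\subsection{Elements in a unique maximal subgroup}
Sylow subgroups that lie in a unique maximal subgroup are studied in \cite{BBGT}. We need the following statement about elements of order $p$.

\begin{lem}\label{grouplem}
Let $G=T\lan g\ran$ be almost simple with socle $T$, where $g$ has order $p$ and lies in a unique maximal subgroup $L$. Then $\lan g,g^x\ran=G$ for every $x\notin L$, the prime $p$ is odd, and the Sylow $p$-subgroups of $G$ are cyclic.
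\end{lem}
\begin{proof}
The subgroup $L$ does not contain $T$, so it is self-normalizing. Hence $g^x\notin L$ for $x\notin L$, and $\lan g,g^x\ran=G$. Since $G$ is not dihedral, $p$ is odd.

Suppose that a Sylow subgroup $S\ni g$ is not cyclic. We use two observations.
\begin{itemize}
\item[(1)] Every proper subgroup of $T$ normalized by $g$ lies in $L$. So such subgroups do not generate $T$.
\item[(2)] If $g$ is central in a Sylow $p$-subgroup, then $L$ contains the normalizers of all its non-trivial subgroups. That is, $L$ is strongly $p$-embedded.
\end{itemize}

\emph{Alternating groups.} Here $G=A_n$ with $n\ge2p$. If $g$ has at least three orbits, the alternating groups on the complements of two of them contradict (1). Otherwise $n=2p$ and $g$ consists of two $p$-cycles. Then $g$ preserves a partition into two blocks and a partition into $p$ pairs. The stabilizer of the first is maximal and does not contain the stabilizer of the second.

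\emph{Sporadic groups and the Tits group.} Here $G=T$, and $G$ has only one class of maximal subgroups of index prime to $p$. By the lists of maximal subgroups in \cite{At}, this happens with $S$ non-cyclic only for $G=J_3$ and $p=3$, and then $L$ is solvable. An element of order $3$ in $J_3$ either has centralizer $3\times A_6$ or is central in a Sylow subgroup. In both cases $L$ contains a subgroup $3\times A_6$, by (2) in the second case. This is impossible.

\emph{Lie type in characteristic $p$.} The element $g$ normalizes a Borel subgroup $B$ of $T$. If it had several orbits on the nodes of the diagram of $T$, the corresponding parabolic subgroups would contradict (1). As $p$ is odd, $T$ therefore has rank one, and $L\cap T=B$.

If $g\notin T$, then $g$ is conjugate in ${\rm Aut}(T)$ to a field automorphism \cite[4.9.1]{GLS}, so it normalizes a second Borel subgroup. This contradicts (1). If $g\in T$, then $T$ is ${\rm PSL}_2(q)$ with $q>p$, or ${\rm PSU}_3(q)$, or ${}^2G_2(q)$ with $q>3$. In these cases $g$ lies, respectively, in a subgroup ${\rm PSL}_2(p)$, in a subgroup ${\rm SL}_2(q)$ or ${\rm SO}_3(q)$, and in a subgroup ${}^2G_2(3)$. These subgroups are proper and have no normal Sylow $p$-subgroup, so they do not lie in $B$. This is again a contradiction.

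\emph{Lie type in characteristic $r\ne p$.} The number of parabolic subgroups opposite to a given one is a power of $r$. So if $g$ normalizes a proper parabolic subgroup, it also normalizes an opposite one, contrary to (1). By the Borel--Tits theorem, $g$ then normalizes no non-trivial $r$-subgroup of $T$. Thus $|C_T(g)|$ is prime to $r$.

This excludes field, graph and graph-field automorphisms \cite[4.7.3, 4.9.1]{GLS}. Hence $g$ is a regular semisimple element of the adjoint algebraic group. Its Kac coordinates are all positive, so $p$ is at least the Coxeter number. Outside type $A_{p-1}$, it follows that $p$ does not divide the order of the Weyl group. Then $G=T$, and $S$ is abelian because it normalizes a maximal torus. The same conclusion holds for $T={\rm PSL}^\epsilon_p(q)$ when $p\nmid q-\epsilon$, by the structure of the Sylow subgroups of ${\rm GL}_p^\epsilon(q)$.

Let $T={\rm PSL}^\epsilon_p(q)$ with $p\mid q-\epsilon$. A lift of $g$ to ${\rm GL}^\epsilon_p(q)$ has characteristic polynomial $X^p-a$, where $a$ lies in the group $Z$ of scalars. So we may take it to be a monomial matrix.

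Suppose that $a\notin Z^p$. Then $G={\rm PGL}^\epsilon_p(q)$, and $L$ contains the monomial subgroup, of order $(q-\epsilon)^{p-1}p!$. It also contains a torus of order $(q^p-\epsilon)/(q-\epsilon)$ centralizing $g$. By Zsigmondy's theorem this torus does not lie in the monomial subgroup. But the monomial subgroup is maximal unless $G={\rm PGL}_3(4)$, see \cite{KL,BHR}, and no maximal subgroup of ${\rm PGL}_3(4)$ has order divisible by $3^3\cdot7$. So $a\in Z^p$. Then $g$ is conjugate to the image of ${\rm diag}(1,\zeta,\dots,\zeta^{p-1})$, where $\zeta$ has order $p$. This element lies in $T$ and is central in a Sylow subgroup.

Thus in all remaining cases $G$ is simple, has $p$-rank at least two, and has a strongly $p$-embedded subgroup by (2). By \cite[7.6.1]{GLS}, such a group is of Lie rank one in characteristic $p$, alternating, sporadic, the Tits group, or ${\rm PSL}_3(4)$ with $p=3$. Only the last has not yet been excluded. It has three classes of maximal subgroups $A_6$, all of index prime to $3$, and this is a contradiction.
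\end{proof}

\subsection{The cyclic case}
We return to the minimal counterexample and set $H=N_G(Q)\subseteq L$. The Sylow $p$-subgroups are cyclic, so $Q$ is the only subgroup of order $p$ in $H$. For the same reason, a subgroup of $G$ with a non-trivial normal $p$-subgroup normalizes exactly one conjugate of $Q$. Equivalently, it has exactly one fixed point on $G/H$.

We will construct a cover with two branch points, make their wild loci overlap, and then remove one of the branch points. The convexity argument in Step 2 is borrowed from the theory of $p$-adic differential equations; see \cite{KX}.

\begin{proof}[Proof of Lemma \ref{keylem}]
Step 1. \emph{A cover with two branch points.} Choose $x\notin L$, work over $k((\veps))$, and set $\lambda=\veps^2$. Consider the $Q$-torsor $y^p-y=z$ on $|\veps|\le|z|<\infty$ and the $Q^x$-torsor $y^p-y=\lambda/z$ on $0<|z|\le|\veps|$. Both are trivial on the circle $|z|=|\veps|$. Gluing the induced torsors gives an algebraic $G$-torsor $Y$ on $\bfG_m$. It is geometrically connected because $\lan Q,Q^x\ran=G$.

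Now choose a different real valuation on the abstract field $k((\veps))$, trivial on $k$ and with $|\lambda|>1$. Let $K$ be a completed algebraic closure for this valuation. The local descriptions of $Y$ hold over the henselizations at $0$ and $\infty$. So they still hold on small punctured $K$-discs around these points.

Step 2. \emph{$Y$ is wildly ramified at the Gauss point $\eta_r$ of every radius $r>0$.} Let $\xi$ be a rational point over $\eta_r$ after an extension of $K$. Let $\sigma(r)\le r$ be the radius of the largest open disc around $\xi$ over which $Y$ splits. The Hasse derivatives $\partial_i$ with respect to $z$ extend to $\calO(Y)$, and Taylor's formula gives
$$-\log\sigma(r)=\max_b\ \limsup_{i\to\infty}\ \tfrac1i\log|\partial_ib|_r.$$
Here $b$ runs over a finite set of generators of $\calO(Y)$ that includes $z^{\pm1}$, and $|\ |_r$ is the maximum over the points above $\eta_r$.

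If $c\in\calO(Y)$ has characteristic polynomial $\sum_jc_jX^{|G|-j}$, then $|c|_r=\max_{j\ge1}|c_j|_r^{1/j}$. The $c_j$ are Laurent polynomials, so $\log|c|_r$ is convex in $\log r$. Hence $\log\sigma$ is concave in $\log r$. The two Artin--Schreier equations give $\sigma(r)=1$ for large $r$ and $\sigma(r)=r^2/|\lambda|$ for small $r$. By concavity,
$$\sigma(r)\le\min(1,r^2/|\lambda|)<r\qquad\text{for all }r>0.$$

On the other hand, every $c$ in the completed residue field at $\eta_r$ satisfies $|c(z)-c(\xi)|\le(r'/r)|c|$ on the disc of radius $r'<r$ around $\xi$. By Hensel's lemma, an unramified extension of this field splits over such a disc, and so does a further extension by radicals of order prime to $p$. So tameness at $\eta_r$ would give $\sigma(r)=r$. The claim follows.

Step 3. \emph{Reduction to $H$ near the segment $[0,\infty]$.} By Step 2, each decomposition group over $\eta_r$ has a non-trivial normal $p$-subgroup. So $Y/H$ has exactly one point of degree one over $\eta_r$, and $Y/H\to\bfG_m$ is a local isomorphism at that point \cite[3.4.1]{Be}. There are also sections of $Y/H$ on punctured discs around $0$ and $\infty$. By uniqueness, all these local sections agree along the segment, and hence they glue on a neighborhood of it.

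The complement of this neighborhood in $\bfG_m^\an$ is compact. It lies in the union of finitely many disjoint open discs $D_i^\circ=\{|z-a_i|<|c_i|\}$ with $|c_i|<|a_i|$, whose closed discs $D_i$ are also disjoint. Set $C_i=D_i-D_i^\circ$ and $O=\bfP^{1,\an}-\bigcup D_i^\circ$. Then $Y$ is induced from an $H$-torsor $E$ on $O-\{0,\infty\}$. There is at least one disc, since $Y$ is connected, so $O$ is affinoid.

Step 4. \emph{Removing the branch point $0$.} The local monodromy groups of $E$ at $0$ and $\infty$ have order $p$, so they equal $Q$. Hence $E/Q$ extends to $O$. The twist $\calL\subseteq{\rm Aut}_H(E)$ of $Q$ depends only on $E/Q$, so it extends to $O$ as well. It is the kernel of $\varphi-1$ on the line bundle $\calN=\calL\otimes_{\bfF_p}\calO_O$.

Near $0$, the torsor $E$ is given by an Artin--Schreier class with a simple pole. Choose a section $s_0$ of $\calN$ with the opposite polar part at $0$ and no other poles on $O$. Order the discs so that $|a_1|\le|a_2|\le\cdots$, and set
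$$s=s_0\prod_i(1-z/a_i)^{N_i},\qquad 1\ll N_1\ll N_2\ll\cdots.$$
On $C_i$, the factor $1-z/a_i$ has norm less than $1$, and the later factors have norm at most $1$. So $s$ is as small as we wish on every $C_i$. It has the same polar part as $s_0$ at $0$, and it is meromorphic at $\infty$.

Let $E'$ be the twist of $E$ by the $\calL$-torsor $(\varphi-1)^{-1}(s)$. Then $E'$ extends to an $H$-torsor on $O-\{\infty\}$, its local monodromy at $\infty$ lies in $Q$, and $E'\simeq E$ on each $C_i$. Glue $E'\times^HG$ to the torsors $Y|_{D_i}$. By Lemma \ref{stdlem}(i), we obtain an algebraic $G$-torsor $Y'$ on $\bfA^1_K$.

Step 5. \emph{The contradiction.} Take a component of $Y'$ that meets $E'$ near infinity. Its stabilizer is $Q$-admissible, so it lies in $M\subseteq L$. This component therefore defines a section of $Y'/L$. On the connected space $O-\{\infty\}$, that section agrees with the one defined by $E'$.

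Since $E'\simeq E$ on the circles and $Y'=Y$ on the discs, the section of $Y/L$ defined by $E$ extends over every $D_i$. Thus $Y/L$ has a section on $\bfG_m^\an$. This is impossible, because $Y$ is connected and $L\ne G$.
\end{proof}

\section{Examples and discussion}\label{examsec}

\subsection{Examples}

\begin{exam}\label{mainexam}
Let $q$ be a power of $p$, let $\ell$ be an odd prime dividing $q-1$, and let $\zeta\in\bfF_q$ have order $\ell$. Choose $a,b\in{\rm GL}_\ell(\bfF_q)$ of order $\ell$ with $ab=\zeta ba$. For $d\ge1$, conjugation by $a\otimes1$ and $b\otimes1$ defines an action of $A=(\bfZ/\ell)^2$ on the quasisimple group $P={\rm SL}_{d\ell}(\bfF_q)$. Set $G_d=P\rtimes A$. Then $p(G_d)=P$, and for $t\ge2$ all these groups satisfy the condition of Harbater and van der Put.

Suppose that two commuting elements of $G_d$ lift the generators of $A$. They act on $P$ by conjugation by matrices $m_1=u_1(a\otimes1)$ and $m_2=u_2(b\otimes1)$ with $u_i\in P$, and their commutation means that $m_1m_2=\zeta m_2m_1$. Taking determinants, we see that every subspace stable under $m_1$ and $m_2$ has dimension divisible by $\ell$.

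For $d=1$, the fixed space of a non-trivial $p$-subgroup normalized by $m_1$ and $m_2$ would be a proper non-zero stable subspace. So $(\ast_t)$ fails. By Theorem \ref{mainth}(iii), $G_1$ is not a Galois group over any $X_{n,t}$, although it is a split extension of $(\bfZ/\ell)^2$ by a quasi-$p$ group.

For $d\ge2$, the group $A$ normalizes the unipotent radical $Q$ of the stabilizer of an $\ell$-dimensional subspace, and $\lan Q^P\ran=P$. So $G_d$ is a Galois group over $X_{n,t}$ for all $t\ge2$. No abelian subgroup surjecting onto $A$ normalizes a Sylow $p$-subgroup, since it would then stabilize a line. Thus one cannot restrict $(\ast_t)$ to Sylow subgroups.
\end{exam}

\begin{exam}
Let $F=\bfF_q((s))$. If $G=\lan Q^G\ran\Gamma$ as in Theorem \ref{largeth}, then the wild inertia subgroup of $\Gamma$ can be absorbed into $Q$. Hence $G$ is a Galois group over $\bfA^1_F$ if and only if $G=\lan Q^G\ran\lan\sigma,\tau\ran$ for a $p$-subgroup $Q$ and elements $\sigma,\tau$ normalizing it, where $\tau$ has order prime to $p$ and $\sigma\tau\sigma^{-1}=\tau^q$. Here we use that $\Gal_F$ splits over its tame quotient, which is generated by two elements with this relation.
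\end{exam}

\subsection{Discussion}
Two questions are left open. The first concerns covers that are wild along several branches, when $p(G)$ is a product of smaller normal subgroups. Theorem \ref{mainth}(ii) then gives $t$ pairs $(Q_i,A_i)$, and we have not determined which such systems come from a cover.

The second is Abhyankar's global problem for complements of hyperplanes in $\bfP^n$ \cite{HOPS}. Our construction uses the completeness of the tubular neighborhood to descend from $F((\veps))$ to $F$. The function field of $\bfP^n$ is not large, so this step has no global counterpart.

\end{document}
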